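\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Max}{\mathrm{Max}}
\newcommand{\Lit}{\mathrm{Lit}}
\newcommand{\Tok}{\mathrm{Tok}}
\newcommand{\Key}{\mathrm{Key}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\WW}{\mathbb W}

\begin{document}

\title[No effective syntax at the finite level]{Preservation at the finite level has no effective syntax: graphs, semigroups and pseudovarieties.}
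\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 03C13, 03C40; Secondary: 03D35, 08B26, 68Q19, 20M07}

\begin{abstract}
We show that the failure of the classical preservation theorems on finite structures cannot be repaired by a change of syntax. The main result is that no recursively enumerable set of first order sentences defines exactly the first order definable hereditary classes of finite graphs. So the {\L}o\'s-Tarski Theorem has no effective replacement at the finite level, and a search proposed by Alechina and Gurevich has a negative outcome. The same construction rules out replacements for Lyndon's theorems on monotonicity and on surjective homomorphisms, for preservation under subalgebras or quotients of finite semigroups, and for the $\mathsf{SP}$- and $\mathsf{HSP}$-Preservation Theorems for finite algebras. It also yields a hereditary class of finite graphs that has first order definitions, none of which can be proved hereditary in ZFC, if ZFC is consistent.
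\end{abstract}

\maketitle

\section{Introduction}
A preservation theorem matches a closure property of a class of models with a syntactic form for its axioms. Model theory and universal algebra share the standard examples: universal sentences for closure under substructures, positive sentences for closure under homomorphic images, and equations for varieties. Each of these matches is lost when only finite models are admitted. The counterexamples show that the classical form is too weak, but they leave room for a better one, and Alechina and Gurevich~\cite{alegur} proposed a search for such new syntactic characterisations. We show that in the best known cases there are none.

Fix a closure condition on classes of finite structures, and call a sentence \emph{closed} if its class of finite models satisfies the condition. A \emph{syntax} for the condition is a set $\Gamma$ of first order sentences that is
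\begin{itemize}
\item \emph{sound}: every member of $\Gamma$ is closed; and
\item \emph{complete}: every closed sentence has the same finite models as some member of $\Gamma$.
\end{itemize}
The syntax is \emph{effective} if $\Gamma$ is recursively enumerable. This is a very mild demand. It is met by any fragment given by a grammar, and by the image of any logic under a computable translation into first order logic.
\begin{quotation}
\noindent{\em The Effective Syntax Problem.} At the finite level, is there an effective syntax for closure under substructures? Is there one for monotonicity, or for closure under homomorphic images?
\end{quotation}

After some preliminaries, three ``Toolkit'' sections build a single family of examples.
\begin{itemize}
\item Section~\ref{sec:frame} shows how to recognise a finite chain by its top element, in a way that survives the deletion of both elements and tuples.
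\item Section~\ref{sec:select} constructs, from a Turing machine, a set quantifier that can be eliminated provided that the machine never halts.
\item Section~\ref{sec:graphs} moves the construction into graphs.
\end{itemize}
Two ``Result'' sections then solve the problem.
\begin{itemize}
\item Section~\ref{sec:relational} shows that there is no effective syntax for closure under substructures, extensions or injective homomorphisms, nor for monotonicity, even amongst graphs (Theorem~\ref{thm:main} and Corollary~\ref{cor:list}). There is also none for closure under surjective homomorphisms (Theorem~\ref{thm:surj}).
\item Section~\ref{sec:algebra} shows that there is none for closure under subalgebras or quotients amongst finite semigroups (Theorem~\ref{thm:semigroup}), and none for pseudovarieties of algebras (Theorem~\ref{thm:pv}).
\end{itemize}

Since everything rests on Section~\ref{sec:select}, we outline it here. A Turing machine $\mathcal T$ gives systems of Boolean constraints, one for each $n$, that are solvable for large $n$ if $\mathcal T$ halts and are never solvable otherwise. We build a structure $\YY_n$ containing both literals for every variable, and a structure $\XX_n$ containing one literal for every variable, with no record of its sign. A solution of the $n$th system embeds $\XX_n$ in $\YY_n$. Neither structure displays a computation, and in fact one can compute the eventual truth value of any sentence along either sequence. If $\mathcal T$ does not halt, we find a hereditary sentence true in every $\YY_n$ and false in every $\XX_n$. If $\mathcal T$ halts, there can be no such sentence. An effective syntax would therefore enumerate the machines that do not halt.

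The difficulty is to say in first order logic that a structure has no copy of $\XX_n$, since this quantifies over choices of literals. We give each literal half of a certificate. One half reveals nothing, but the two halves belonging to one variable reveal the signs of all chosen literals, and so produce a solution. If $\mathcal T$ does not halt, the chosen literals can therefore have no rivals, and this makes them definable.

We now place the results in context.

\subsection{Preservation theorems}
Tait~\cite{tai} refuted the {\L}o\'s-Tarski Theorem at the finite level, as did Gurevich and Shelah (see~\cite{gur}). Chen and Flum~\cite{cheflu} extended the failure to graphs. Lyndon's theorem that monotone sentences have positive equivalents was refuted at the finite level by Ajtai and Gurevich~\cite{ajtgur}, with simpler examples due to Stolboushkin~\cite{sto} and Kuperberg~\cite{kup}. On the other side, Rossman~\cite{ros} proved that the existential positive sentences remain a syntax for closure under homomorphisms in relational signatures. Our results show that nothing of this kind survives if the homomorphisms are required to be injective, or to be surjective.

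Trakhtenbrot's Theorem makes it undecidable whether a given sentence is closed under substructures at the finite level. This does not answer the Effective Syntax Problem: closure under homomorphisms is undecidable as well, and yet has an effective syntax.

\subsection{Candidates for a new syntax}
The closest earlier work tests particular candidates. Rosen and Weinstein~\cite{roswei} asked whether the first order classes closed under extensions can always be defined in existential fragments of stronger logics, and whether a bounded number of quantifier alternations suffices. Negative answers were given by Grohe~\cite{gro} and by Dawar and Sankaran~\cite{dawsan}, respectively. Those theorems concern specific fragments and are not consequences of ours. We know of no earlier result that excludes every effective syntax for one of the conditions treated here. A theorem of that form, for the different property of having a finite answer to a database query, is due to Stolboushkin and Taitslin~\cite{stotai}.

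\subsection{Pseudovarieties}
A \emph{pseudovariety} is a class of finite algebras closed under homomorphic images ($\mathsf H$), subalgebras ($\mathsf S$) and finite direct products ($\mathsf P_{\rm fin}$). Ham and Jackson~\cite{hamjac} found finitely generated pseudovarieties that are first order definable but have no $\forall^*\exists^*$ definition. Their examples refute the classical $\mathsf S$-, $\mathsf{SP}$- and $\mathsf{HSP}$-Preservation Theorems at once. Theorem~\ref{thm:pv} refutes all effective replacements for these three theorems at once, although our pseudovarieties are not claimed to be finitely generated.

\subsection{Sources of the method}
Our treatment of pseudovarieties draws on the argument of \cite[Section~6]{hamjac}, which builds on Clark, Davey, Jackson and Pitkethly~\cite{CDJP}. There, a second order quantifier over homomorphisms is removed at the finite level by naming each kernel with extremal elements. A sentence is then tested in a quotient by substituting a definable congruence for equality. We use both devices in Lemma~\ref{lem:pv}, and Lemma~\ref{lem:frame} resembles the first. The main step, in Section~\ref{sec:select}, is to make the removal of a second order quantifier correct only under the assumption that a machine does not halt.

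The chains of Section~\ref{sec:frame} are a variant of those of Tait and of Gurevich and Shelah. The two half certificates resemble the test for double spending of Chaum, Fiat and Naor~\cite{CFN}. Coding universal classes by discriminator algebras, as in Section~\ref{sec:algebra}, is classical; see McKenzie~\cite{mck} and \cite[Chapter~IV]{bursan}.

\section{Preliminaries}
\subsection{Structures}
All signatures are finite, and all structures are finite and nonempty. A \emph{graph} is an $\{E\}$-structure in which $E$ is symmetric and irreflexive. Substructures are induced, and \emph{hereditary} means closed under substructures. A relational structure $\ZZ'$ is a \emph{weak substructure} of $\ZZ$ if its universe and each of its relations are contained in those of $\ZZ$. So closure under weak substructures allows the deletion of both elements and tuples. An element is \emph{isolated} if it occurs in no tuple of any relation. We write $[n]=\{1,\dots,n\}$.

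\subsection{Uniform sequences}
A sequence of structures $(\ZZ_n)_{n\geq1}$ is \emph{uniform} if a single finite list of first order formul{\ae} describes each $\ZZ_n$ in the linear order $\langle[n];<\rangle$, in the following sense.
\begin{itemize}
\item The universe of $\ZZ_n$ is a disjoint union of finitely many \emph{sorts}, each a definable subset of some power $[n]^d$ with $d\geq0$.
\item Each relation, and the graph of each operation, is definable once a sort is chosen for each argument.
\end{itemize}
To \emph{compute} a uniform sequence is to compute such a list.
\medskip

\noindent\fbox{\parbox{0.95\textwidth}{\noindent\textsf{Eventual truth}\\
Instance: a uniform sequence $(\ZZ_n)$ and a sentence $\psi$ in its signature.\\
Question: does $\ZZ_n\models\psi$ hold for all large $n$?}}
\medskip

\begin{lem}\label{lem:eventual}
Every sentence has an eventually constant truth value along every uniform sequence, and \textsf{Eventual truth} is decidable.
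\end{lem}
\begin{proof}
Rewrite $\psi$ with the graphs of the operations in place of the operations. Split each quantifier into cases according to sort, replace it by a block of quantifiers over $[n]$, and substitute the defining formul{\ae} for the atoms. This computes a sentence $\psi'$ such that $\ZZ_n\models\psi$ if and only if $\langle[n];<\rangle\models\psi'$. Let $k$ be the quantifier rank of $\psi'$. Any two linear orders with at least $2^k$ elements agree on sentences of rank $k$ \cite[Theorem~3.6]{lib}, so it suffices to evaluate $\psi'$ at $n=2^k$.
\end{proof}

A sentence \emph{separates} $(\mathbb P_n)$ from $(\mathbb Q_n)$ if it is true in $\mathbb P_n$ and false in $\mathbb Q_n$ for all large $n$. Throughout, a Turing machine \emph{halts} if it halts when started on the blank tape.

\begin{lem}\label{lem:criterion}
Let $\Gamma$ be a set of sentences. Suppose that from each Turing machine $\mathcal T$ one can compute uniform sequences $(\mathbb P_n)$ and $(\mathbb Q_n)$ such that some member of $\Gamma$ separates $(\mathbb P_n)$ from $(\mathbb Q_n)$ if and only if $\mathcal T$ does not halt. Then $\Gamma$ is not recursively enumerable.
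\end{lem}
\begin{proof}
Separation is decidable by Lemma~\ref{lem:eventual}. An enumeration of $\Gamma$ would therefore give an enumeration of the machines that do not halt.
\end{proof}

\subsection{Computations as constraints}
A \emph{position} is a member of $[n]^3$. Suppose that for each $\vec\varepsilon\in\{0,1\}^r$ we have a formula $\chi_{\vec\varepsilon}(p_1,\dots,p_r)$ in the signature $\{<\}$, where each $p_i$ is a triple of variables. For an $r$-tuple $\vec p$ of positions, the \emph{pattern} $(\vec p,\vec\varepsilon)$ is \emph{forbidden} if $\langle[n];<\rangle\models\chi_{\vec\varepsilon}(\vec p)$. A \emph{solution of size $n$} is a map $f\colon[n]^3\to\{0,1\}$ such that no pattern $(\vec p,(f(p_1),\dots,f(p_r)))$ is forbidden. The next lemma is the usual tableau construction.

\begin{lem}\label{lem:tableau}
From a Turing machine $\mathcal T$ one can compute $r$ and formul{\ae} $\chi_{\vec\varepsilon}$ such that there are solutions of all large sizes if $\mathcal T$ halts, and no solutions of any size otherwise.
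\end{lem}
\begin{proof}
We may assume that $\mathcal T$ is deterministic, starts on the first cell of a one-way tape, never moves off the left end, and repeats its last configuration after halting. Number by $1,\dots,m$ the possible descriptions of a cell: a tape letter, together with a state if the head is present. For $n<m$ forbid every pattern. For $n\geq m$, read $f(s,i,j)=1$, where $s\leq m$, as saying that cell $j$ has description $s$ at time $i$. Require that
\begin{itemize}
\item each cell has exactly one description at each time;
\item time $1$ shows the initial configuration;
\item the description of cell $j$ at time $i+1$ is the one that $\mathcal T$ determines from cells $j-1,j,j+1$ at time $i$, with cells outside $[n]$ treated as blank;
\item no cell carries a nonhalting state at time $n$.
\end{itemize}
Each violation is witnessed on at most $r=\max\{m,4\}$ positions, and the witnesses are definable from $<$. Shorter witnesses are padded by repeating a position. The head is within the first $n$ cells up to time $n$. So for $n\geq m$ there is a solution exactly when $\mathcal T$ has halted by time $n$.
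\end{proof}

\section{Toolkit: naming a chain by its top element}\label{sec:frame}
Consider a relational signature containing unary symbols $\Min$, $\Max$ and binary symbols $S$, $\prec$. We do not assume that $\prec$ is an order, since transitivity is lost when tuples are deleted.

\begin{defn}
A \emph{run} is a sequence $c_1,\dots,c_m$ of distinct elements, with $m\geq1$, such that $\Min(c_1)$ holds, $S(c_i,c_{i+1})$ holds for $i<m$, and $c_i\prec c_j$ whenever $i<j$. It is \emph{full} if also $\Max(c_m)$ holds. A structure is \emph{framed} if
\begin{enumerate}
\item[(F1)] at most one element satisfies $\Min$, each element has at most one $S$-successor, and no element satisfying $\Max$ has an $S$-successor;
\item[(F2)] for every run $c_1,\dots,c_m$, the elements $z$ with $z\prec c_m$ are exactly $c_1,\dots,c_{m-1}$.
\end{enumerate}
\end{defn}
Condition (F2) quantifies over sequences of unbounded length, but it makes each run recoverable from its last entry.

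\begin{lem}\label{lem:frame}
\begin{enumerate}
\item A framed structure has at most one full run. A weak substructure $\ZZ'$ of a framed structure $\ZZ$ is framed, and a full run of $\ZZ'$ is the full run of $\ZZ$.
\item Being framed is first order definable amongst finite structures. There is a formula that defines, in each framed structure, the set of entries of the full run \textup(the empty set if there is none\textup). On this set, $\prec$ is the order of the run.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By (F1), of any two runs one is an initial segment of the other, and a full run has no proper extension. Condition (F1) clearly passes to $\ZZ'$. A run $c_1,\dots,c_m$ of $\ZZ'$ is a run of $\ZZ$. In $\ZZ'$ the element $c_m$ has the $\prec$-predecessors $c_1,\dots,c_{m-1}$, and it has no others because it has no others in $\ZZ$. The claims follow.

(2) Put $D(x)=\{x\}\cup\{z\mid z\prec x\}$. Call $x$ a \emph{tip} if $\prec$ restricts to a strict linear order on $D(x)$ whose greatest element is $x$, whose least element satisfies $\Min$, and whose consecutive elements are related by $S$. This is a first order property of $x$. By finiteness, listing $D(x)$ in increasing order gives a run whenever $x$ is a tip. We claim that (F2) is equivalent to the following pair of first order conditions.
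\begin{enumerate}
\item[(a)] No element satisfying $\Min$ has a $\prec$-predecessor.
\item[(b)] If $x$ is a tip, $y\notin D(x)$, $S(x,y)$ holds and $z\prec y$ for all $z\in D(x)$, then the $\prec$-predecessors of $y$ are exactly the members of $D(x)$.
\end{enumerate}
Both are instances of (F2). Conversely, assume (a) and (b), and prove (F2) for a run $c_1,\dots,c_m$ by induction on $m$. The case $m=1$ is (a). For $m>1$, the induction hypothesis for the proper initial segments shows that $c_{m-1}$ is a tip with $D(c_{m-1})=\{c_1,\dots,c_{m-1}\}$. Now (b) applies with $y=c_m$.

Finally, in a framed structure the last entry $x$ of any run is a tip, and the run is the increasing list of $D(x)$. So the full run consists of those $z$ that lie in $D(x)$ for some tip $x$ satisfying $\Max$.
\end{proof}

\section{Toolkit: eliminating a set quantifier unless a machine halts}\label{sec:select}
\begin{thm}\label{thm:core}
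From a Turing machine $\mathcal T$ one can compute a relational signature $\sigma$, a $\sigma$-sentence $\alpha$ and uniform sequences $(\XX_n)$, $(\YY_n)$ with the following properties.
\begin{enumerate}
\item For all $n$ we have $\YY_n\models\alpha$ and $\XX_n\not\models\alpha$, and this remains so when isolated elements are added.
\item If $\mathcal T$ does not halt, then $\alpha$ is closed under weak substructures.
\item If $\mathcal T$ halts, then $\XX_n$ is isomorphic to a weak substructure of $\YY_n$ for all large $n$.
\end{enumerate}
\end{thm}
We first define $\alpha$ and prove the lemma that makes it work. Take $r$ and the forbidden patterns from Lemma~\ref{lem:tableau}. The signature $\sigma$ consists of $\Min,\Max,S,\prec$ and four further symbols, which we write as
\[
\Lit(p,c),\qquad \Tok(c,\ell,t),\qquad \Key(c,q,u),\qquad \Con(\ell_1,\dots,\ell_r).
\]
Here $p$ and $q$ stand for triples, so the arities are $4$, $3$, $5$ and $r$. Informally, $c$ is a literal for the variable $p$, it issues the token $t$ to the literal $\ell$, and it holds the key $u$ for the variable $q$. The relation $\Con$ says that $r$ literals are consistent. A sign will be read by comparing a token issued by one literal with a key held by its opposite.

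\begin{defn}\label{defn:select}
Let $\ZZ$ be a framed $\sigma$-structure with a full run of length $n$. Identify this run with $[n]$, so that positions are triples from the run.
\begin{itemize}
\item An element $c$ is a \emph{candidate} at the position $p$ if $\Lit(p,c)$ holds and for every position $q$ there is $u$ with $\Key(c,q,u)$.
\item A \emph{selection} is a family $(x_p)_{p\in[n]^3}$, where $x_p$ is a candidate at $p$, such that for all positions $p,q$ there is $t$ with $\Tok(x_p,x_q,t)$, and $\Con(x_{q_1},\dots,x_{q_r})$ holds for all positions $q_1,\dots,q_r$.
\item $\ZZ$ is \emph{resolved} if there is exactly one candidate at each position, and these candidates form a selection.
\item $\ZZ$ is \emph{honest} if the following holds for all positions $p,q_1,\dots,q_r$ and all elements $c\neq c'$, $\ell_i$, $t_i$, $u_i$. If $\Lit(p,c)$, $\Lit(p,c')$ and $\Con(\ell_1,\dots,\ell_r)$ hold, and
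\[
\Lit(q_i,\ell_i),\quad \Tok(c,\ell_i,t_i),\quad \Key(c',q_i,u_i)
\]
hold for $i=1,\dots,r$, then the pattern $(\vec q,\vec\varepsilon)$ is not forbidden, where $\varepsilon_i=1$ if $t_i=u_i$ and $\varepsilon_i=0$ otherwise.
\end{itemize}
\end{defn}
The existence of a selection is a second order statement. Being resolved and being honest are first order: by Lemma~\ref{lem:frame}(2) we can quantify over positions, and can evaluate the formul{\ae} $\chi_{\vec\varepsilon}$ on the full run with $\prec$ in place of $<$. Let $\alpha$ be a first order sentence saying that
\begin{quotation}
\noindent the structure is framed and, if it has a full run, then it is honest and not resolved.
\end{quotation}

\begin{lem}\label{lem:unique}
Let $\ZZ$ be framed and honest, with a full run of length $n$. If there is no solution of size $n$, then $\ZZ$ has a selection if and only if it is resolved.
\end{lem}
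\begin{proof}
A resolved structure has a selection by definition. Conversely, let $(x_q)$ be a selection, and suppose that at some position $p$ there is a candidate $c'\neq x_p$. Put $c=x_p$. For each position $q$, choose $t_q$ with $\Tok(c,x_q,t_q)$, using the definition of a selection. Choose also $u_q$ with $\Key(c',q,u_q)$, using the fact that $c'$ is a candidate. Define $f(q)=1$ if $t_q=u_q$, and $f(q)=0$ otherwise.

Let $q_1,\dots,q_r$ be any positions. Then $\Con(x_{q_1},\dots,x_{q_r})$ holds, so honesty applies with $\ell_i=x_{q_i}$, $t_i=t_{q_i}$ and $u_i=u_{q_i}$. It says that the pattern $(\vec q,(f(q_1),\dots,f(q_r)))$ is not forbidden. So $f$ is a solution of size $n$, a contradiction. Hence $x_p$ is the only candidate at $p$ for every $p$, and $\ZZ$ is resolved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Both $\XX_n$ and $\YY_n$ contain $[n]$, with $\Min=\{1\}$, $\Max=\{n\}$, the successor relation as $S$ and the usual strict order as $\prec$. These four relations have no other tuples. So both structures are framed, with full run $1,\dots,n$.

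The other elements of $\YY_n$ are the \emph{literals} $(p,\varepsilon)\in[n]^3\times\{0,1\}$ and the \emph{tokens} $\langle c,\ell\rangle$, one for each ordered pair of literals. For $c=(p,\varepsilon)$ write $\bar c=(p,1-\varepsilon)$. The tuples of $\Lit$, $\Tok$ and $\Key$ are all those of the forms
\[
\Lit(p,(p,\varepsilon)),\qquad \Tok(c,\ell,\langle c,\ell\rangle),\qquad \Key(c,q,\langle\bar c,(q,1)\rangle).
\]
The relation $\Con$ consists of the tuples $((q_1,\varepsilon_1),\dots,(q_r,\varepsilon_r))$ for which $(\vec q,\vec\varepsilon)$ is not forbidden.

The other elements of $\XX_n$ are distinct elements $x_p$, $t_{pq}$ and $u_{pq}$, for $p,q\in[n]^3$. The remaining tuples are all those of the forms
\[
\Lit(p,x_p),\qquad \Tok(x_p,x_q,t_{pq}),\qquad \Key(x_p,q,u_{pq}),\qquad \Con(x_{q_1},\dots,x_{q_r}).
\]
Both sequences are uniform, with sorts that are copies of $[n]$, $[n]^3$ and $[n]^6$.

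(1) The structure $\XX_n$ is resolved, so it fails $\alpha$. The structure $\YY_n$ has two candidates at each position, so it is not resolved. To see that it is honest, take elements as in Definition~\ref{defn:select}. Then $c'=\bar c$, so $t_i=\langle c,\ell_i\rangle$ and $u_i=\langle c,(q_i,1)\rangle$. Thus $t_i=u_i$ exactly when $\ell_i=(q_i,1)$, which means that $\ell_i=(q_i,\varepsilon_i)$ for each $i$. As $\Con(\ell_1,\dots,\ell_r)$ holds, $(\vec q,\vec\varepsilon)$ is not forbidden. Isolated elements play no part in any of the conditions.

(2) Suppose that $\mathcal T$ does not halt, that $\ZZ\models\alpha$, and that $\ZZ'$ is a weak substructure of $\ZZ$. By Lemma~\ref{lem:frame}(1), $\ZZ'$ is framed. If it has no full run then it satisfies $\alpha$. Otherwise its full run is the full run of $\ZZ$, so the two structures have the same positions and the same forbidden patterns. A failure of honesty in $\ZZ'$ would be a failure in $\ZZ$, so $\ZZ'$ is honest.

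Suppose that $\ZZ'$ is resolved. Then it has a selection, and the same family is a selection in $\ZZ$. There are no solutions, by Lemma~\ref{lem:tableau}, so Lemma~\ref{lem:unique} shows that $\ZZ$ is resolved. This contradicts $\ZZ\models\alpha$. Hence $\ZZ'\models\alpha$.

(3) If $\mathcal T$ halts and $n$ is large, there is a solution $f$ of size $n$. Put $c_p=(p,f(p))$. Map $\XX_n$ to $\YY_n$ by fixing $[n]$ and sending
\[
x_p\mapsto c_p,\qquad t_{pq}\mapsto\langle c_p,c_q\rangle,\qquad u_{pq}\mapsto\langle\bar c_p,(q,1)\rangle.
\]
This map is injective, since no $\bar c_p$ equals any $c_{p'}$. It preserves $\Con$ because $f$ is a solution, and it preserves the other relations by construction.
\end{proof}

\section{Toolkit: passing to graphs}\label{sec:graphs}
The signature in Theorem~\ref{thm:core} depends on the machine. Closure under weak substructures allows us to remove this dependence by a simple incidence coding.

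\begin{thm}\label{thm:graphs}
From a Turing machine $\mathcal T$ one can compute an $\{E\}$-sentence $\varphi$ and uniform sequences of graphs $(\GG_n)$, $(\HH_n)$ with the following properties.
\begin{enumerate}
\item For all $n$ we have $\HH_n\models\varphi$ and $\GG_n\not\models\varphi$, and this remains so when isolated vertices are added. The graph $\GG_n$ has at least $n$ isolated vertices.
\item If $\mathcal T$ does not halt, then the class of all finite $\{E\}$-structures satisfying $\varphi$ is closed under weak substructures.
\item If $\mathcal T$ halts, then $\GG_n$ is isomorphic to an induced subgraph of $\HH_n$ for all large $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $\sigma$, $\alpha$, $\XX_n$ and $\YY_n$ from Theorem~\ref{thm:core}. Choose distinct odd numbers $\lambda(R,i)\geq5$, one for each symbol $R\in\sigma$ and each argument place $i$ of $R$.

For a $\sigma$-structure $\ZZ$, form a graph $\enc(\ZZ)$ by starting with the elements of $\ZZ$ and adding a separate gadget for each symbol $R$ and each tuple $(a_1,\dots,a_k)\in R$. The gadget has a \emph{centre} $g$ and \emph{ports} $g_1,\dots,g_k$, with $g_i$ adjacent to $g$ and to $a_i$. A triangle is attached at $g$, and a cycle of length $\lambda(R,i)$ is attached at $g_i$; all other vertices of these cycles are new. Without the attached cycles the graph is bipartite, with the ports on one side. Each attached cycle meets the rest of the graph in a single vertex. So the attached cycles are the only odd cycles.

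Let $\delta_R(x_1,\dots,x_k)$ say that there are $g,g_1,\dots,g_k$ such that $g$ lies on a triangle and, for each $i$,
\begin{itemize}
\item $E(g,g_i)$ and $E(g_i,x_i)$ hold and $g\neq x_i$;
\item $g_i$ lies on a cycle of length $\lambda(R,i)$ that avoids $g$ and $x_i$.
\end{itemize}
This is an existentially quantified conjunction of $E$-atoms and inequalities. For an $\{E\}$-structure $\WW$, let $\dec(\WW)$ be the $\sigma$-structure on the same universe in which each $R$ is defined by $\delta_R$. If $\WW'$ is a weak substructure of $\WW$, then $\dec(\WW')$ is a weak substructure of $\dec(\WW)$.

We claim that $\dec(\enc(\ZZ))$ is $\ZZ$ together with isolated elements. Every tuple of $R$ satisfies $\delta_R$. Conversely, take witnesses for $\delta_R(x_1,\dots,x_k)$. The vertex $g_i$ lies on an attached cycle of length $\lambda(R,i)$ and has neighbours off that cycle, so it is the $i$th port of a gadget for $R$. Its two neighbours off the cycle are the centre and an element of $\ZZ$. Elements of $\ZZ$ lie on no triangle, so $g$ is the centre and $x_i$ is the element. All the ports $g_i$ therefore belong to the gadget with centre $g$, and $(x_1,\dots,x_k)$ is the tuple of that gadget. The same argument applies if isolated vertices are added to $\enc(\ZZ)$.

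Let $\varphi$ be $\alpha$ with each $R$ replaced by $\delta_R$, so that $\WW\models\varphi$ if and only if $\dec(\WW)\models\alpha$. Let $\GG_n$ and $\HH_n$ be $\enc(\XX_n)$ and $\enc(\YY_n)$, each with $n$ isolated vertices added. These sequences are uniform: for each symbol $R$, each choice of sorts for its arguments and each vertex of its gadget, we add one sort indexed by the corresponding tuples of $R$.

Now (1) and (2) follow from the same parts of Theorem~\ref{thm:core}. For (3), observe that if $\ZZ'$ is a weak substructure of $\ZZ$, then $\enc(\ZZ')$ is obtained from $\enc(\ZZ)$ by deleting vertices.
\end{proof}

\section{No effective syntax for the {\L}o\'s-Tarski and Lyndon theorems}\label{sec:relational}
We can now prove the main result. Its hypotheses are weaker than both soundness and completeness, so that it covers several closure conditions together.

\begin{thm}\label{thm:main}
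Let $\Gamma$ be a set of $\{E\}$-sentences such that
\begin{enumerate}
\item for each $\psi\in\Gamma$, the finite graphs satisfying $\psi$ are closed under induced subgraphs, or are closed under deleting edges;
\item every sentence that is closed under weak substructures is equivalent on finite graphs to a member of $\Gamma$.
\end{enumerate}
Then $\Gamma$ is not recursively enumerable.
\end{thm}
\begin{proof}
We apply Lemma~\ref{lem:criterion} to the sequences $(\HH_n)$ and $(\GG_n)$ of Theorem~\ref{thm:graphs}. If $\mathcal T$ does not halt, then $\varphi$ is equivalent on finite graphs to a member of $\Gamma$, and this member separates $(\HH_n)$ from $(\GG_n)$.

Suppose that $\mathcal T$ halts and that $\psi\in\Gamma$ separates $(\HH_n)$ from $(\GG_n)$. Choose $n$, at least the quantifier rank of $\psi$, so large that $\HH_n\models\psi$, that $\GG_n\not\models\psi$, and that $\GG_n$ can be identified with an induced subgraph of $\HH_n$. Then $\psi$ is not closed under induced subgraphs.

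Let $\GG_n^+$ be obtained from $\HH_n$ by deleting every edge that is not an edge of $\GG_n$. This is $\GG_n$ with extra isolated vertices. As $\GG_n$ already has $n$ isolated vertices, Duplicator wins the $n$-round Ehrenfeucht-Fra\"{\i}ss\'e game on $\GG_n$ and $\GG_n^+$: she copies nonisolated vertices and repeated moves, and answers each new isolated vertex with a new isolated vertex. So $\GG_n^+\not\models\psi$, and $\psi$ is not closed under deleting edges either. This contradicts (1).
\end{proof}

A sentence is \emph{monotone} if its finite models are closed under adding tuples to relations.

\begin{cor}\label{cor:list}
Consider either the finite graphs, or all finite structures in a relational signature with a symbol of arity at least $2$. There is no effective syntax for closure under substructures, for closure under extensions, for closure under injective homomorphisms, or for monotonicity.
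\end{cor}
\begin{proof}
Negating the sentences where necessary, we obtain a syntax for closure under substructures, under weak substructures, or under deleting tuples. For graphs, each such syntax satisfies the hypotheses of Theorem~\ref{thm:main}.

In the other case, fix a symbol $R$ of arity at least $2$. Represent a graph by the structure in which $R=\{(x,y,\dots,y)\mid E(x,y)\}$ and all other relations are empty. Each sentence of the syntax translates effectively into an $\{E\}$-sentence that holds in a graph exactly when the original holds in its representation. The translations satisfy (1). They also satisfy (2), because replacing $E(x,y)$ by $R(x,y,\dots,y)$ preserves closure under weak substructures.
\end{proof}

For surjective homomorphisms we use the familiar device of a relation for inequality; compare~\cite{kup}.

\begin{thm}\label{thm:surj}
In the signature of two binary relations, there is no effective syntax for closure under surjective homomorphisms.
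\end{thm}
\begin{proof}
Call the relations $E$ and $N$. For a graph $\GG$, let $\widehat\GG$ be its expansion in which $N$ is inequality. With $\varphi$ as in Theorem~\ref{thm:graphs}, let $\widehat\varphi$ be
\[
\exists x\,N(x,x)\ \vee\ \big(\forall x\forall y\,(x\neq y\rightarrow N(x,y))\wedge\neg\varphi\big).
\]
This sentence separates $(\widehat\GG_n)$ from $(\widehat\HH_n)$.

Suppose that $\mathcal T$ does not halt, and let $h$ be a surjective homomorphism from a model of $\widehat\varphi$. If the model has an $N$-loop, so does the image. Otherwise $N$ is inequality and $\varphi$ fails in the model. If $h$ is not injective, it creates an $N$-loop. If $h$ is bijective, then all distinct elements of the image are $N$-related, and $\varphi$ fails in the image by Theorem~\ref{thm:graphs}(2). So $\widehat\varphi$ is closed under surjective homomorphisms, and any complete syntax has a member separating the two sequences.

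Suppose that $\mathcal T$ halts. For large $n$, the identity map is a surjective homomorphism from $\widehat{\GG_n^+}$ onto $\widehat\HH_n$. The strategy in the previous game shows that $\widehat{\GG_n^+}$ and $\widehat\GG_n$ agree on sentences of rank at most $n$. So no member of a sound syntax separates $(\widehat\GG_n)$ from $(\widehat\HH_n)$. Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

One might try to obtain a syntax by admitting just the sentences that can be proved closed. Theorem~\ref{thm:main} shows that this always loses some class.

\begin{cor}
Let $T$ be a consistent, recursively axiomatised theory extending Peano arithmetic or ZFC. There is a first order definable class of finite graphs, closed under subgraphs, such that for no sentence $\psi$ defining it does $T$ prove that $\psi$ is hereditary on finite graphs.
\end{cor}
\begin{proof}
The statement that $\psi$ is hereditary on finite graphs is $\Pi^0_1$, and $T$ proves only true $\Pi^0_1$ statements. So the sentences that $T$ proves hereditary form a recursively enumerable set satisfying Theorem~\ref{thm:main}(1). This set must fail (2).
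\end{proof}

These results are sharp in two respects. The set of all hereditary sentences is a syntax whose complement is recursively enumerable, so ``recursively enumerable'' cannot be replaced by ``co-recursively enumerable''. It also matters that the syntax consists of first order sentences. The statements ``every substructure satisfies $\psi$'' define only hereditary classes and include all the first order ones, but they belong to monadic second order logic.

\section{No effective syntax for semigroups and pseudovarieties}\label{sec:algebra}
We turn to algebraic signatures, beginning with the operators $\mathsf H$ and $\mathsf S$. A class closed under either one is closed under retracts.

\begin{thm}\label{thm:semigroup}
Let $\Gamma$ be a set of sentences in one binary operation. Suppose that the finite semigroups satisfying any member of $\Gamma$ are closed under retracts, and that every sentence closed under $\mathsf H$ and $\mathsf S$ is equivalent on finite semigroups to a member of $\Gamma$. Then $\Gamma$ is not recursively enumerable. In particular, there is no effective syntax for closure under $\mathsf H$, $\mathsf S$ or $\mathsf{HS}$, either amongst finite semigroups or amongst all finite algebras with one binary operation.
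\end{thm}
\begin{proof}
For an algebra $\mathbf A$, let $\gamma(\mathbf A)$ be the $\{E\}$-structure on its universe in which $E(x,y)$ means $xy\neq x(xx)$. If $\mathbf B$ is a subalgebra of $\mathbf A$, then $\gamma(\mathbf B)$ is a substructure of $\gamma(\mathbf A)$. If $\mathbf B$ is a homomorphic image of $\mathbf A$, then any choice of preimages is an injective homomorphism from $\gamma(\mathbf B)$ to $\gamma(\mathbf A)$. So when $\mathcal T$ does not halt, the first order statement $\gamma(\mathbf A)\models\varphi$ is closed under $\mathsf H$ and $\mathsf S$.

For a graph $\GG$, let $\Nil(\GG)$ consist of the vertices, the ordered pairs of adjacent vertices, and an element $0$. Put $xy=(x,y)$ when $x,y$ are adjacent vertices, and let all other products be $0$. Every product of three elements is $0$, so this is a semigroup, and $\gamma(\Nil(\GG))$ is $\GG$ with isolated vertices added. Hence the statement above separates the uniform sequence $(\Nil(\HH_n))$ from the uniform sequence $(\Nil(\GG_n))$. When $\mathcal T$ does not halt, some member of $\Gamma$ does so too.

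If $\GG$ is an induced subgraph of $\HH$, then $\Nil(\GG)$ is a subsemigroup of $\Nil(\HH)$, and sending every other element to $0$ is a retraction onto it. So when $\mathcal T$ halts, no member of $\Gamma$ separates the sequences. Now apply Lemma~\ref{lem:criterion}.
\end{proof}

To obtain closure under products as well, we place the graphs in the subdirectly irreducible quotients.

\begin{thm}\label{thm:pv}
In the signature of one binary and one $4$-ary operation, no recursively enumerable set of sentences, each closed under subalgebras, contains a definition of every first order definable pseudovariety. In particular, there is no effective syntax for closure under $\mathsf{SP}_{\rm fin}$ or under $\mathsf{HSP}_{\rm fin}$.
\end{thm}
The proof needs one lemma. For a graph $\GG$, let $\GG^*$ be the algebra on its vertices with the operations
\[
x\cdot y=\begin{cases}x&\text{if $E(x,y)$,}\\ y&\text{otherwise,}\end{cases}
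\qquad\quad
s(u,v,x,y)=\begin{cases}x&\text{if $u=v$,}\\ y&\text{otherwise.}\end{cases}
\]
The subalgebras of $\GG^*$ are the algebras of the induced subgraphs. Adjacency is recovered by the formula $x\neq y\wedge x\cdot y=x$. So for each $\{E\}$-sentence $\psi$ there is a sentence $\psi^\circ$ whose models are exactly the algebras $\GG^*$ with $\GG\models\psi$.

Let $\pi_{c,d}(u,v)$ be the formula $s(u,v,c,d)=c$. Let $\psi^*$ say that
\begin{quotation}
\noindent for all $a\neq b$ there are $c,d$ such that $\pi_{c,d}$ defines a congruence that does not contain $(a,b)$, and the quotient satisfies $\psi^\circ$.
\end{quotation}
This is first order: as in \cite[Section~6]{hamjac}, the last clause is expressed by replacing equality with $\pi_{c,d}$ throughout $\psi^\circ$.

\begin{lem}\label{lem:pv}
\begin{enumerate}
\item If $\GG$ has at least two vertices, then $\GG^*\models\psi^*$ if and only if $\GG\models\psi$.
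\item If $\psi$ is hereditary on finite graphs, then the finite models of $\psi^*$ form a pseudovariety.
\end{enumerate}
\end{lem}
\begin{proof}
(1) On $\GG^*$, the relation $\pi_{c,d}$ is equality when $c\neq d$ and is total when $c=d$.

(2) Let $\mathscr V$ be the class of algebras that embed in a finite product of algebras $\GG^*$ with $\GG\models\psi$, the empty product included. It is closed under $\mathsf S$ and $\mathsf P_{\rm fin}$, and it contains every finite model of $\psi^*$. We show that each $\mathbf A\in\mathscr V$ satisfies $\psi^*$ and has all its quotients in $\mathscr V$.

Write $\mathbf A\leq\prod_{i\in I}\GG_{(i)}^*$, where $I$ is finite and each $\GG_{(i)}$ satisfies $\psi$. As $\psi$ is hereditary, we may assume that each projection is onto. For $u,v\in A$ put $\Delta(u,v)=\{i\in I\mid u_i\neq v_i\}$. Let $\theta$ be a congruence of $\mathbf A$ and let $(a,b)\notin\theta$. Amongst the pairs $(c,d)\notin\theta$ with $\Delta(c,d)\subseteq\Delta(a,b)$, choose one for which $\Delta(c,d)$ is minimal. Fix $i\in\Delta(c,d)$, and note that $a_i\neq b_i$.

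For any $u,v\in A$, the element $w=s(u,v,c,d)$ has
\[
\Delta(c,w)=\Delta(c,d)\cap\Delta(u,v)\quad\text{and}\quad \Delta(w,d)=\Delta(c,d)\setminus\Delta(u,v).
\]
At least one of $(c,w)$ and $(w,d)$ lies outside $\theta$. By minimality, $\Delta(u,v)$ either contains $\Delta(c,d)$ or is disjoint from it. So $w=c$ if and only if $u_i=v_i$; that is, $\pi_{c,d}$ is the kernel of the $i$th projection. Taking $\theta$ to be equality, we obtain $\mathbf A\models\psi^*$.

Return to a general $\theta$, and suppose that $(u,v)\in\theta$. Then $w$ is congruent to $s(u,u,c,d)=c$, so $(w,d)\notin\theta$. Minimality gives $\Delta(w,d)=\Delta(c,d)$, and hence $u_i=v_i$. So the $i$th projection factors through $\mathbf A/\theta$, where it separates $a/\theta$ from $b/\theta$. As $(a,b)\notin\theta$ was arbitrary, $\mathbf A/\theta\in\mathscr V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pv}]
Let $\Gamma$ be a set of sentences, each closed under subalgebras, that contains a definition of every first order definable pseudovariety. The sequences $(\HH_n^*)$ and $(\GG_n^*)$ are uniform, and $\varphi^*$ separates the first from the second by Lemma~\ref{lem:pv}(1). If $\mathcal T$ does not halt, then $\varphi^*$ defines a pseudovariety by Lemma~\ref{lem:pv}(2), so some member of $\Gamma$ separates the sequences. If $\mathcal T$ halts, then $\GG_n^*$ embeds in $\HH_n^*$ for all large $n$, so no member of $\Gamma$ separates them. By Lemma~\ref{lem:criterion}, $\Gamma$ is not recursively enumerable.
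\end{proof}

The operation $s$ is essential to our treatment of products. In relational signatures it is open whether the universal Horn sentences are a syntax for closure under substructures and products (see \cite[Problem~1]{alegur} and \cite{hamjac}), and our construction does not settle even the following weaker question.

\begin{question}
In relational signatures, is there an effective syntax for closure under substructures and finite direct products?
\end{question}

\end{document}
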